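\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cP}{{\cal P}}
\newcommand{\cL}{{\cal L}}
\DeclareMathOperator{\ca}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\square$\medskip}
\begin{document}

\title{\bf A Local Energy Approach to the Asymptotics of the Fekete Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimal logarithmic energy of $n$ points, down to and including the term of order $n$, for two classes of plane sets which need have no smoothness. The first consists of all non-polar compact subsets of the line or, more generally, of an Ahlfors regular curve. Here the coefficient of $n$, finite or not, is expressed through the entropy of the equilibrium measure. The same theorem extends the expansion of Sandier and Serfaty to all continuous confining fields on the line. The second class consists of self-similar Cantor sets, such as the middle-third set. Here the coefficient of $n\log n$ is the reciprocal of the dimension of harmonic measure, and the term of order $n$ converges, with no log-periodic oscillation. We also show that for a generic continuum the linear term does not exist.
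\end{abstract}

\section{Introduction}

For a finite set $X\subset\C$ let $\Delta(X)=\prod_{x\ne y}|x-y|$, the product being over ordered pairs. The Fekete points of a compact set $K$ maximize $\Delta$ among its $n$-point subsets. We denote the maximum by $\Delta_n(K)$, so that $-\log\Delta_n(K)$ is the least energy of $n$ unit charges on $K$. Two cases are exactly solvable. On the unit circle the roots of unity are extremal and $\Delta_n=n^n$. On $[-1,1]$ the work of Stieltjes and Schur leads to the discriminant of a Jacobi polynomial, and $\Delta_n=2^{-n(n-1)}(2n)^ne^{o(n)}$. For a general set of positive capacity, the theorem of M. Fekete \cite{Fe} and G. Szeg\H{o} says that
\begin{equation}
E_n(K):=\log\Delta_n(K)-n^2\log\ca K
\end{equation}
is $o(n^2)$. Finding the true behaviour of $E_n(K)$ is the plane case of the next-order problem for minimal energy (see \cite{BHS} for a survey of such problems).

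Precise answers have so far required smoothness. Ch. Pommerenke \cite{Po} treated analytic Jordan curves, and J. S. Brauchart \cite{Br} gave the complete expansion for an interval. Analogues at positive temperature, for smooth curves and arcs, are found in \cite{CJ}, \cite{CJV}, \cite{JW}. For rough sets there are estimates. Thus $E_n=O(n\log n)$ if the Green function is H\"older continuous, by the energy inequalities of I. E. Pritsker \cite{Pr}, and M. Baker \cite{Ba} proved a bound of this order in complex dynamics. As far as we know, even the leading term of $E_n$ has not been found for the middle-third Cantor set.

The work closest to ours is that of E. Sandier and S. Serfaty \cite{SS} on charges on the line in an external field. They identified the linear term with the entropy
\begin{equation}\label{S}
S(\mu)=\int\log(2\pi\rho)\,d\mu
\end{equation}
of the equilibrium measure $\mu$, where $\rho$ is its density with respect to length. They assume that the support is a finite union of intervals, and that $\rho$ is $C^{1/2}$ and bounded below by a multiple of the square root of the distance to the gaps. The equilibrium measure of a real compact set, in the absence of a field, never satisfies these assumptions.

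In this paper we dispense with smoothness. Let $\om$ be the equilibrium measure of $K$ and $g$ its Green function with pole at infinity. Put $S(\om)=+\infty$ if $\om$ has no density. We will prove that for every non-polar $K$ whose outer boundary lies on an Ahlfors regular curve, and in particular for every non-polar compact $K\subset\R$,
\begin{equation}\label{main1}
\lim_{n\to\infty}\frac{E_n(K)-n\log n}{n}=S(\om)+2\sum_{x\in K}g(x)\in(-\infty,+\infty].
\end{equation}
Only irregular points contribute to the sum. For sets of zero length the limit is infinite, and the term $n\log n$ itself has to be corrected. We will prove that for self-similar Cantor sets in the plane (defined in Sections 5 and 7),
\begin{equation}\label{main2}
E_n(K)=\frac{n\log n}{D}+c(K)\,n+o(n),
\end{equation}
where $D$ is the Hausdorff dimension of $\om$. The existence of $c(K)$ contrasts with the behaviour of Riesz energies with a large exponent, whose normalized minimum on the middle-third set has no limit \cite{BoHS}, \cite{RV}.

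Both results come from expressing the energy, relative to a continuous background, as a sum of local contributions. For (\ref{main1}) these are indexed by discs, and for (\ref{main2}) by the cylinders of the Cantor set.

\section{The excess functional}

We use the standard facts of potential theory as presented in \cite{ST}. Write
$$
U^m(z)=\int\log\frac1{|z-w|}\,dm(w),\qquad I(m,m')=\int U^m dm',\qquad I(m)=I(m,m).
$$
Put $V=-\log\ca K$, so that $g=V-U^\om\ge0$ on all of $\C$. Let $\nu_X$ be the counting measure of a finite set $X$. For a positive measure $m$ of compact support and finite energy, define
\begin{equation}\label{F}
F(X;m)=\log\Delta(X)+2\sum_{x\in X}U^m(x)-I(m).
\end{equation}
This is $-I(\nu_X-m)$ with the diagonal removed; up to sign, it is the quantity in the splitting formula of \cite{SS}. It has the following properties.

\head{F1.} If $|X|=N$ and $M>0$, then
$$
\log\Delta(X)+N^2V=F(X;M\om)+(N-M)^2V+2M\sum_{x\in X}g(x).
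$$

\head{F2.} Let $X_i$ be independent random sets of fixed sizes with $\Ex\,\nu_{X_i}=m_i$, and let $\sum m_i=m$. Then
$$
\Ex F\Big(\bigcup X_i;m\Big)=\sum_i\Ex F(X_i;m_i),\qquad
\Ex F(X_i;m_i)=\Ex\log\Delta(X_i)+I(m_i).
$$

\head{F3.} If $m$ has mass $n$ and $U^m$ is continuous, the supremum of $F(X;m)$ over all $n$-point sets $X\subset\C$ equals its supremum over those in $\supp m$.

\medskip
Indeed, {\bf F1} follows by substitution. In {\bf F2} the mutual energies of the measures $\nu_{X_i}-m_i$ have mean zero. For {\bf F3}, regard $F$ as a function of one of the points. It is upper semicontinuous, subharmonic off $\supp m$, and tends to $-\infty$ at infinity. Hence the points can be moved to $\supp m$, one at a time, without decreasing $F$.

For a probability measure $\mu$ we put
$$
F_n(\mu)=\sup\{F(X;n\mu):\ X\subset\supp\mu,\ |X|=n\}.
$$

\section{Decomposition over discs}

We now represent the logarithm as a superposition of indicators of discs, as C. Fefferman and R. de la Llave \cite{FL} did for the Coulomb kernel. Equip the set of open discs $B=B(y,t)$ with the measure
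$$
d\lambda=\frac{dA(y)\,dt}{\pi t^3},
$$
where $dA$ is area. This measure is invariant under similarities, and for every $x$,
\begin{equation}\label{lam}
\lambda\{B\ni x:\ t_1<t<t_2\}=\log(t_2/t_1).
\end{equation}
Choose a unit disc uniformly among those containing $0$, and let $c$ be the length of the chord that it cuts from $\R$. Given $c$, the origin is uniformly distributed on the chord. The disc therefore contains a given $u>0$ with probability $\Ex(1-u/c)_+$. It follows that
\begin{equation}\label{ker}
\begin{split}
\lambda\{B\ni x,x':\ t<T\}&=\Ex\int_0^T\Big(1-\frac{|x-x'|}{tc}\Big)_+\frac{dt}t\\
&=\log\frac T{|x-x'|}+\kappa+o(1),\qquad \kappa:=\Ex\log c-1,
\end{split}
\end{equation}
as $T\to\infty$, uniformly for bounded $|x-x'|$. Under an integral over discs we abbreviate
$$
N=\nu_X(B),\qquad m=m(B),\qquad d=N-m.
$$

\head{Proposition 1.} {\it Let $m$ have mass $n=|X|$, and let $U^m$ be finite on $X$. For every $\tau>0$,}
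\begin{equation}\label{dec}
F(X;m)=-n(\log\tau+\kappa)+\int_{t<\tau}(N-d^2)\,d\lambda-\int_{t\ge\tau}d^2\,d\lambda .
\end{equation}

\head{Proof.} Since $d^2-N=N(N-1)-2Nm+m^2$, equation (\ref{ker}) gives
$$
\int_{t<T}(d^2-N)\,d\lambda=-F(X;m)-n(\log T+\kappa)+o(1).
$$
By (\ref{lam}), $\int_{\tau\le t<T}N\,d\lambda=n\log(T/\tau)$. Let $T\to\infty$. \done

The only information about $X$ that we shall use is that $N$ is an integer. Let $\{v\}$ be the fractional part of $v$, and put $q(v)=v-\{v\}(1-\{v\})$. With $k=N-\lfloor m\rfloor$ we have
\begin{equation}\label{int1}
N-d^2=q(m)+2\{m\}d-k(k-1)\le q(m)+2\{m\}d .
\end{equation}
(For point processes, the use of $k(k-1)\ge0$ is known as Yamada's condition.) We also have
\begin{equation}\label{int2}
N-d^2\le 2m\,{\bf 1}_{N\ge1}.
\end{equation}
This is clear for $N=0$. For $N\ge1$ write $N-d^2=m+d(1-d)$; if $d(1-d)>0$, then $d(1-d)\le1-d\le m$.

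Note that $q(v)/v$ is continuous and lies in $[0,1]$. The constant in (\ref{S}) will come from the function
$$
J(L)=\int_{B\ni0,\ t<L}\frac{q(|B\cap\R|)}{|B\cap\R|}\,d\lambda .
$$

\head{Lemma 1.} {\it As $L\to\infty$, $J(L)=\log(2\pi L)+\kappa+o(1)$. The difference $J(L)-\log^+L$ is bounded on $(0,\infty)$.}

\head{Proof.} We have $J(L)=\Ex\int_0^{Lc}q(v)v^{-2}dv$, and $q(v)=v^2$ for $v\le1$. Stirling's formula is equivalent to
$$
\int_1^\infty\{v\}(1-\{v\})\,v^{-2}dv=2-\log2\pi .
$$
Thus $\int_0^Yq(v)v^{-2}dv-\log^+Y$ is bounded and tends to $\log2\pi-1$. Since $\Ex|\log c|<\infty$, both assertions follow. \done

\section{Regular curves and the entropy}

Let $\Gamma$ be a rectifiable curve, not necessarily simple, and let $s$ be one-dimensional Hausdorff measure on $\Gamma$. We call $\Gamma$ Ahlfors regular if $s(B(z,r))\le A_0r$ for all $z$ and $r$. For a probability measure $\mu$ on $\Gamma$, define $S(\mu)$ by (\ref{S}) if $d\mu=\rho\,ds$, and put $S(\mu)=+\infty$ otherwise. If $S(\mu)<\infty$, then $\log\rho\in L^1(\mu)$.

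\head{Lemma 2.} {\it Let $S(\mu)<\infty$. There is a function $\eta$, with $\eta(\ep)\to0$ as $\ep\to0$, such that for all $n$ and all $n$-point sets $X\subset\C$,
$$
\int\log^+\frac{\ep}{n\dist(z,X)}\,d\mu(z)\le\eta(\ep).
$$
Moreover, $U^\mu$ is continuous.}

\head{Proof.} Put $\delta=A_0\ep$. The set on which the integrand exceeds $a>0$ has $s$-measure at most $\delta e^{-a}$. Its $\mu$-measure is therefore at most $\mu\{\delta\rho^2>e^a\}+(\delta e^{-a})^{1/2}$. Integration in $a$ gives the bound $\int\log^+(\delta\rho^2)d\mu+2\sqrt\delta$, which tends to zero. The case $n=1$ shows that $U^\mu$ is a uniform limit of potentials with truncated kernels. \done

\head{Theorem 1.} {\it For every probability measure $\mu$ of finite energy on an Ahlfors regular curve,}
$$
\lim_{n\to\infty}\frac{F_n(\mu)-n\log n}{n}=S(\mu).
$$

\head{Proof of the upper bound.} We may assume that $S(\mu)<\infty$. Fix $0<\ep<1<L<R$, and apply (\ref{dec}) to an $n$-point set $X\subset\Gamma$, with $m=n\mu$ and $\tau=L/n$. All the error terms below are independent of $X$.

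A disc containing $z$ and a point of $X$ has radius at least $\dist(z,X)/2$. Hence (\ref{int2}), (\ref{lam}) and Lemma 2 give
\begin{equation}\label{small}
\int_{t<\ep/n}(N-d^2)\,d\lambda\le2n\,\eta(2\ep).
\end{equation}
Let ${\cal M}_n$ be the set of discs with $\ep/n\le t<L/n$. By (\ref{int1}),
\begin{equation}\label{mid}
\int_{{\cal M}_n}(N-d^2)\,d\lambda\le\int_{{\cal M}_n}q(m)\,d\lambda+2\int W_n\,d(\nu_X-m),
\end{equation}
where
$$
W_n(x)=\int_{B\in{\cal M}_n,\ B\ni x}\{m\}\,d\lambda,\qquad 0\le W_n\le\Lambda:=\log(L/\ep).
$$

For $\mu$-almost every $x$ we have $\rho(x)>0$, and the images of $ns$ and $n\mu$ under $z\mapsto n(z-x)$ converge vaguely to the length measure on a line through $0$ and to $\rho(x)$ times that measure, respectively. This follows from rectifiability and the differentiation theorem \cite{Ma}. Fix such an $x$, and let $x_n\in\Gamma$ with $n(x_n-x)$ bounded. As $\Gamma$ is connected, $s(B(x_n,r))\ge r$ for small $r$, so all limit points of $n(x_n-x)$ lie on the line. Consequently the images of $n\mu$ under $z\mapsto n(z-x_n)$ have the same limit. That limit gives a non-integer mass to almost every disc containing $0$. By bounded convergence, $W_n(x_n)$ tends to a number depending only on $\rho(x)$. Hence
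\begin{equation}\label{osc}
\osc_{\Gamma\cap B(x,2eR/n)}W_n\longrightarrow0\qquad\mbox{for $\mu$-almost every }x .
\end{equation}
The same blow-up gives
\begin{equation}\label{mid1}
\begin{split}
\int_{{\cal M}_n}q(m)\,d\lambda&=n\int d\mu(x)\int_{B\in{\cal M}_n,\ B\ni x}\frac{q(m)}m\,d\lambda\\
&\le n\int J(L\rho)\,d\mu+o(n).
\end{split}
\end{equation}

To estimate the last term of (\ref{mid}), we average over the set ${\cal B}_n$ of discs with $R/n<t<eR/n$ which meet $\Gamma$. The $t$-neighbourhood of $\Gamma$ has area $O(t)$ for small $t$, so $\lambda({\cal B}_n)\le Cn/R$ for large $n$, with $C=C(\Gamma)$. For each $B\in{\cal B}_n$,
$$
2\int_BW_n\,d(\nu_X-m)\le2\Lambda|d|+2m\osc_{\Gamma\cap B}W_n\le d^2+\Lambda^2+2m\osc_{\Gamma\cap B}W_n .
$$
By (\ref{lam}), the discs of ${\cal B}_n$ containing a given point of $\Gamma$ have total measure $1$. Integrating and using (\ref{osc}), we find
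\begin{equation}\label{mid2}
2\int W_n\,d(\nu_X-m)\le\int_{{\cal B}_n}d^2\,d\lambda+\frac{C\Lambda^2n}R+o(n).
\end{equation}
The integral on the right is absorbed by the last term of (\ref{dec}). Collecting (\ref{small})--(\ref{mid2}),
$$
\limsup_{n\to\infty}\frac{F_n(\mu)-n\log n}n\le\int\big(J(L\rho)-\log L-\kappa\big)d\mu+2\eta(2\ep)+\frac{C\Lambda^2}R .
$$
Let $R\to\infty$, then $\ep\to0$, and finally $L\to\infty$. By Lemma 1 the integrand is dominated by $C+|\log\rho|$ and tends to $\log(2\pi\rho)$.

\head{Proof of the lower bound.} We use stratified sampling, in blocks. Let $\gamma:[0,a]\to\Gamma$ be a parametrization by arc length. Lift $\mu$ to a measure $\tilde\mu$ on $[0,a]$ by the map $x\mapsto\min\gamma^{-1}(x)$. By the area formula, this map carries $s$ to Lebesgue measure on its range. Let $u:(0,1)\to[0,a]$ be the quantile function of $\tilde\mu$, so that $\gamma\circ u$ carries Lebesgue measure to $\mu$.

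The monotone function $u$ is differentiable almost everywhere, and $u'=0$ almost everywhere on the preimage of any null set. If $\tilde\mu$ has a singular part, then $u'=0$ on a set of positive measure. Otherwise $u'=1/(\rho\circ\gamma\circ u)$ almost everywhere. In both cases
\begin{equation}\label{Su}
S(\mu)=\int_0^1\log\frac{2\pi}{u'(v)}\,dv .
\end{equation}

Divide $(0,1)$ into $n$ equal cells. Fix $k$, and group the cells into blocks of $k$ consecutive ones, the last block being possibly shorter. For a block $\beta$, let $k_\beta$ be its number of cells and $l_\beta$ the diameter of the image under $u$ of its interior. Let $m_\beta$ be the image under $\gamma\circ u$ of $n$ times Lebesgue measure on $\beta$. From the $j$-th cell we take the point $\gamma(u((j-\theta_j)/n))$, with $\theta_j$ uniform on $(0,1)$. Different blocks are sampled independently. Within a block we take the $\theta_j$ either all independent or all equal, whichever gives the resulting set $X_\beta$ the larger value of $\Ex F(X_\beta;m_\beta)$. (If two points coincide, $F=-\infty$.) Define a function $G_n$ on $(0,1)$ by
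$$
G_n=k_\beta^{-1}\,\Ex F(X_\beta;m_\beta)-\log n\quad\mbox{on }\beta .
$$
By {\bf F2},
$$
F_n(\mu)\ge n\log n+n\int_0^1G_n\,dv .
$$

For independent $\theta_j$, {\bf F2} expresses $\Ex F(X_\beta;m_\beta)$ as the sum of the energies of $k_\beta$ probability measures, each carried by a set of diameter at most $l_\beta$. Hence
\begin{equation}\label{Gn}
e^{-G_n}\le n\,l_\beta\ \mbox{ on }\beta,\qquad\int_0^1e^{-G_n}dv\le ka .
\end{equation}
The negative parts of the $G_n$ are thus uniformly integrable, and Fatou's lemma applies.

If $u'(v)=0$, then $G_n(v)\to+\infty$ by (\ref{Gn}). For almost every other $v$, the map $\gamma\circ u$ is differentiable at $v$ with speed $u'(v)>0$. Consider the block containing $v$, with all $\theta_j$ equal to $\theta$, and dilate the plane by $n/u'(v)$. This lowers $F$ by $k\log(n/u'(v))$. Up to rigid motions, the dilated points converge to $1-\theta,\dots,k-\theta$, uniformly in $\theta$, and the dilated $m_\beta$ converges to Lebesgue measure on $[0,k]$. By {\bf F2} and the lower semicontinuity of $I$,
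$$
\liminf_{n\to\infty}G_n(v)\ge\log\frac1{u'(v)}+\frac{e_k}k,\qquad
e_k:=2\sum_{j<k}\log j!-k^2\log k+\frac32k^2 .
$$
Stirling's formula gives $e_{k+1}-e_k\to\log2\pi$. We integrate in $v$, let $k\to\infty$, and use (\ref{Su}). \done

\head{Theorem 2.} {\it Let $K$ be a compact set of positive capacity such that $\supp\om$ lies on an Ahlfors regular curve. Then (\ref{main1}) holds.}

\head{Proof.} By {\bf F1}, $E_n(K)\ge F_n(\om)$, and this settles the case $S(\om)=\infty$. Let $S(\om)<\infty$. By Lemma 2, $g$ is continuous, so it vanishes on $\supp\om$. Properties {\bf F1} and {\bf F3} give
$$
E_n(K)\le F_n(\om)+2n\sum_{x\in K}g(x).
$$
Conversely, fix a set $Y$ of $k$ points of $K$ at which $g>0$. Let $X$ be a set of $n-k$ Fekete points of $\supp\om$. Then $\log\Delta(X)=F_{n-k}(\om)-(n-k)^2V$. Since $\nu_X/n\to\om$ and $Y$ is disjoint from $\supp\om$,
$$
\log\Delta(X\cup Y)=\log\Delta(X)+2n\sum_{y\in Y}(g(y)-V)+o(n).
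$$
Therefore $E_n(K)\ge F_{n-k}(\om)+2n\sum_Yg+o(n)$. Apply Theorem 1 and take the supremum over $Y$. \done

\head{Remark 4.1.} Let $S(\mu)<\infty$, and let $X\subset\supp\mu$ attain $F_n(\mu)$ up to $o(n)$. Retaining the term $k(k-1)$ of (\ref{int1}) in the proof, we see that for any fixed $\ep$ and $L$, the discs of ${\cal M}_n$ with $|N-m|>1$ have $\lambda$-measure $o(n)$. In this sense the crystallization found in \cite{SS} requires only finite entropy.

\section{Cantor repellers}

Let $O$ be a Jordan domain. Let $f_1,\dots,f_\ell$, $\ell\ge2$, be holomorphic and univalent near $\overline O$, with the sets $f_i(\overline O)$ disjoint and contained in $O$. The non-empty compact set $K\subset O$ with $K=\bigcup f_i(K)$ is called a Cantor repeller. It is perfect, totally disconnected and regular, so $g=0$ on $K$. A similarity changes $E_n$ by a multiple of $n$, and we may assume that $O\subset B(0,1/4)$. Then $V>0$.

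For a word $w=i_1\dots i_k$ put $|w|=k$, $f_w=f_{i_1}\circ\dots\circ f_{i_k}$ and $K_w=f_w(K)$. Let $T:K\to K$ be $f_i^{-1}$ on $K_i$, and put $\psi=\log|T'|$. A function on $K$ is H\"older if its oscillation on $K_w$ is $O(\theta^{|w|})$ for some $\theta<1$. We need three known results.

\head{H1.} (L. Carleson \cite{Ca}, N. Makarov and A. Volberg \cite{MV}; see also \cite{Vo}.) There is a H\"older function $\varphi$ such that, for Borel sets $E\subset K$,
$$
\om(f_wE)=\int_Ep_w\,d\om,\qquad p_w(x)=\exp\Big(-\sum_{j<|w|}\varphi(T^jf_wx)\Big).
$$

\head{H2.} (The theory of Gibbs measures \cite{Bo}, \cite{PU}.) There is a $T$-invariant probability measure $\tilde\om$, equivalent to $\om$, such that
$$
\int u\cdot(\xi\circ T^k)\,d\om\longrightarrow\int u\,d\om\int\xi\,d\tilde\om
$$
exponentially fast, uniformly for $u,\xi$ of bounded H\"older norm. The Hausdorff dimension of $\om$ is $D=\int\varphi\,d\tilde\om\big/\int\psi\,d\tilde\om>0$.

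\head{H3.} (S. Lalley \cite[Theorem 1]{La}.) Call $\varphi$ lattice if $\varphi=\varphi_0+u\circ T-u$, where $u$ is continuous and $\varphi_0$ takes its values in a discrete subgroup of $\R$. If $\varphi$ is not lattice, then for each $x\in K$,
$$
\#\{w:\ p_w(x)\ge1/t\}\sim C(x)\,t,\qquad t\to\infty .
$$
The exponent of $t$ is $1$ because, by {\bf H1}, the pressure of $-\varphi$ is zero.

\medskip
For a probability measure $\mu$ equivalent to $\om$, put $\mu_w(E)=\mu(f_wE)/\mu(K_w)$. By {\bf H1}, the functions $\log(d\om_w/d\om)$ are uniformly bounded and uniformly H\"older. Let $\cP$ be the closure of the family $\{\om_w\}$ with respect to uniform convergence of densities. It is compact, and each map $\mu\mapsto\mu_i$ sends it continuously into itself. From now on, constants depend only on the repeller.

The numbers $\mu(K_i)$, $\mu\in\cP$, are bounded away from $0$ and $1$. This has two consequences. First, a point lies in boundedly many cylinders $K_w$ with $\om$-measure in a given interval $[r,2r]$. Therefore
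\begin{equation}\label{count}
\#\{w:\ \om(K_w)\ge1/t\}\le Ct .
\end{equation}
Secondly, $\om(K_w)$ decays exponentially in $|w|$, while distinct cylinders of generation $k$ are at distance at least $C^{-k}$. So the measure of a disc is bounded by a positive power of its radius. The potentials $U^\mu$, $\mu\in\cP$, are then uniformly bounded on $K$ and uniformly H\"older continuous in the plane, with some exponent $\alpha>0$.

It is convenient to let the number of points vary. Define
$$
\Phi(M,\mu)=\max\{F(X;M\mu):\ X\subset K\mbox{ finite}\},\qquad M>0,\quad\mu\in\cP .
$$
With $N=|X|$ we have $F(X;M\mu)\le-N(N-1)\log2+CNM$, while $F(\emptyset;M\mu)\ge-CM^2$. Hence the maximum is attained, with $N\le C(M+1)$, and $\Phi$ is continuous.

\head{Proposition 2.} {\it Let $M\ge2$ and $\mu\in\cP$. Let $X$ attain $\Phi(M,\mu)$, and put $N=|X|$, $\sigma=\nu_X-M\mu$. Then
\begin{equation}\label{NM}
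0\le N-M\le C\log M,
\end{equation}
and for every $i$ and every bounded harmonic function $u$ in $f_i(O)$,}
\begin{equation}\label{mom}
\Big|\int_{K_i}u\,d\sigma\Big|\le C\log M\,\sup|u| .
\end{equation}

\head{Proof.} We begin with the usual smearing argument (cf. \cite{Pr}). Replace each point of $X$ by the uniform unit measure on the circle about it of radius $\delta=M^{-1/\alpha}/4$, and call the sum $\nu'$. The logarithmic kernel is positive definite in the unit disc, and smearing does not increase the mutual energy of two points. Hence
$$
0\le I(\nu'-M\mu)\le-\Phi(M,\mu)+N\log(1/\delta)+CNM\delta^\alpha ,
$$
so that $\Phi(M,\mu)\le CM\log M$.

Put $h=-U^\sigma$. Adding a point $z\in K\setminus X$ to $X$ changes $F$ by $2h(z)$. Removing a point $x\in X$ changes it by $-2h_x$, where
$$
h_x=\sum_{y\in X\setminus\{x\}}\log|x-y|+MU^\mu(x).
$$
By maximality, $h\le0$ on $K$ and $h_x\ge0$. Now (\ref{F}) can be written as
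$$
\Phi(M,\mu)=\sum_{x\in X}h_x+M\int(-h)\,d\mu .
$$
It follows that $\int(-h)\,d\mu\le C\log M$. Since $\om\le C\mu$ and $\int(-h)\,d\om=\int U^\om d\sigma=V(N-M)$, we obtain (\ref{NM}).

The function $(N-M)g-h$ is harmonic off $K$, including at infinity, where it equals $(N-M)V$. Its lower limits on $K$ are non-negative, because $h$ is upper semicontinuous. It is therefore non-negative, and Harnack's inequality gives $h=O(\log M)$ on each fixed compact subset of $\C\setminus K$.

Finally, fix $\chi\in C_c^\infty(f_i(O))$ equal to $1$ near $K_i$. Then
$$
\int_{K_i}u\,d\sigma=\frac1{2\pi}\int h\,\nabla^2(\chi u)\,dA .
$$
The function $\nabla^2(\chi u)$ is supported in a fixed compact set disjoint from $K$ and is bounded by $C\sup|u|$. This proves (\ref{mom}). \done

\section{The renewal equation}

Proposition 2 says that each part $K_i$ of an extremal configuration is almost neutral when seen from the others. This allows us to separate the parts with a very small error.

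\head{Proposition 3.} {\it Let $\mu\in\cP$ and $\pi_i=\mu(K_i)$. As $M\to\infty$, uniformly in $\mu$,}
\begin{equation}\label{ren}
\Phi(M,\mu)=\sum_i\Phi(\pi_iM,\mu_i)+M\int\psi\,d\mu+O(\log^2M).
\end{equation}

\head{Proof.} Write a finite set $X\subset K$ as $\bigcup f_i(Y_i)$, and put $\sigma_i=\nu_{Y_i}-\pi_iM\mu_i$. The kernels
$$
k_{ii}(z,w)=\log\Big|\frac{f_i(z)-f_i(w)}{z-w}\Big|,\qquad k_{ij}(z,w)=\log|f_i(z)-f_j(w)|\quad(i\ne j)
$$
are bounded on $O\times O$ and harmonic in each variable. Since $k_{ii}(y,y)=\log|f_i'(y)|=-\psi(f_iy)$, a change of variables in (\ref{F}) gives
\begin{equation}\label{split}
\begin{split}
F(X;M\mu)={}&\sum_iF(Y_i;\pi_iM\mu_i)+M\int\psi\,d\mu\\
&+\sum_{i,j}\iint k_{ij}\,d\sigma_i\,d\sigma_j-\sum_i\int\log|f_i'|\,d\sigma_i .
\end{split}
\end{equation}
Suppose that $|\int u\,d\sigma_i|\le C\log M\sup|u|$ for all $i$ and all bounded harmonic $u$ in $O$. Applying this in each variable, we see that the second line of (\ref{split}) is $O(\log^2M)$.

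The supposition holds if $X$ attains $\Phi(M,\mu)$, by (\ref{mom}) applied to $u\circ f_i^{-1}$. This gives the inequality $\le$ in (\ref{ren}). It also holds if each $Y_i$ attains $\Phi(\pi_iM,\mu_i)$, by (\ref{mom}) for $\sigma_i$, summed over $K_1,\dots,K_\ell$. This gives the opposite inequality. \done

Equation (\ref{ren}), without its error term, has an explicit solution. Put $\xi=\psi-\varphi/D$ and
$$
b(\mu)=\frac1D\int\log\frac{d\mu}{d\om}\,d\mu+\sum_{k\ge0}\int\xi\circ T^k\,d\mu .
$$
Since $\int\xi\,d\tilde\om=0$, the series converges uniformly on $\cP$ by {\bf H2}, and $b$ is continuous. By {\bf H1},
$$
\log\frac{d\mu}{d\om}\circ f_i=\log\pi_i+\log\frac{d\mu_i}{d\om}+\varphi\circ f_i .
$$
Also, $T$ carries $\mu$ to $\sum\pi_i\mu_i$. These two facts yield
$$
b(\mu)=\sum_i\pi_i\Big(\frac{\log\pi_i}D+b(\mu_i)\Big)+\int\psi\,d\mu .
$$
In other words,
$$
\Phi_0(M,\mu):=D^{-1}M\log M+Mb(\mu)
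$$
satisfies (\ref{ren}) exactly.

\head{Theorem 3.} {\it For every Cantor repeller, $E_n(K)=D^{-1}n\log n+O(n)$. If $\varphi$ is not lattice, then (\ref{main2}) holds for some real number $c(K)$.}

\head{Proof.} Let $\zeta$ be a continuous function equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Put
$$
\Psi=\zeta(M)(\Phi-\Phi_0),\qquad Z(M,\mu)=\Psi(M,\mu)-\sum_i\Psi(\pi_iM,\mu_i).
$$
Then $Z$ is continuous and vanishes for $M\le1$. By Proposition 3, $|Z|\le C\log^2(2M)$ for $M\ge1$. Iteration gives the finite sum
\begin{equation}\label{sum}
\Psi(M,\om)=\sum_wZ\big(M\om(K_w),\om_w\big).
\end{equation}
By (\ref{count}), the terms with $2^j\le M\om(K_w)<2^{j+1}$ contribute at most $CM(j+2)^22^{-j}$ in absolute value. Hence $\Psi(M,\om)=O(M)$.

Assume that $\varphi$ is not lattice. We claim that $\Psi(M,\om)/M$ converges. By the last estimate, it is enough to prove this for the right side of (\ref{sum}) with $Z$ replaced by a continuous function of compact support in $(0,\infty)\times\cP$. Fix $r$, and choose a point $x_v\in K_v$ for each word $v$ of length $r$. For large $M$, words shorter than $r$ do not contribute. For the other words $wv$ we have, uniformly in $w$,
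$$
\om(K_{wv})=\om(K_v)\,p_w(x_v)\,(1+O(\theta^r)),\qquad\frac{d\om_{wv}}{d\om_v}=1+O(\theta^r).
$$
By the uniform continuity of $Z$ and by (\ref{count}), the sum differs from
\begin{equation}\label{sum2}
\sum_{|v|=r}\sum_wZ\big(\om(K_v)\,Mp_w(x_v),\om_v\big)
\end{equation}
by at most $\ep_rM$, where $\ep_r\to0$ as $r\to\infty$. By {\bf H3}, the measures $M^{-1}\sum_w\delta_{Mp_w(x)}$ converge vaguely on $(0,\infty)$ to $C(x)\,dt/t^2$. Thus (\ref{sum2}), divided by $M$, converges for each $r$, and the claim follows.

It remains to fix the number of points. A monic polynomial of degree $N$ has maximum modulus at least $e^{-NV}$ on $K$. Hence $\Delta_{N+1}\ge e^{-2NV}\Delta_N$, and $E_N$ increases with $N$. By {\bf F1},
$$
\Phi(M,\om)=\max_N\big(E_N-(N-M)^2V\big),
$$
and by (\ref{NM}) the maximum occurs at some $N\le M+C\log M$. For large $n$ it follows that
$$
\Phi(n-C\log n,\om)\le E_n\le\Phi(n,\om).
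$$
The values of $\Phi_0$ at these two arguments differ by $O(\log^2n)$, and both assertions follow. \done

\head{Remark 6.1.} Renewal theory was applied to hypersingular Riesz energies on fractals by A. Anderson and A. Reznikov \cite{AR}. There the steps of the renewal process are given by the contraction ratios, so the middle-third set is in the lattice case. In (\ref{ren}) the steps are given by harmonic measure, and the outcome is different.

\section{Self-similar sets}

We call the repeller self-similar if all the maps are affine, $f_i(z)=a_iz+b_i$. The middle-third set and the four-corner set are examples. The argument below adapts the rigidity method which Makarov and Volberg \cite{MV}, \cite{Vo} used to compare $\om$ with Hausdorff measure.

\head{Theorem 4.} {\it For a self-similar Cantor repeller, $\varphi$ is not lattice. Consequently (\ref{main2}) holds.}

\head{Proof.} Suppose that $\varphi=\varphi_0+u\circ T-u$ as in {\bf H3}.

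1. The function $\varphi_0$ is continuous with discrete values, so it is constant on the cylinders of some generation $r$. Fix a word $v$ of length $r$. Then
$$
-\log p_{wv}(x)=\sum_{j<|w|+r}\varphi_0(T^jf_{wv}x)+u(x)-u(f_{wv}x).
$$
The terms with $j<|w|$ do not depend on $x$, and those with $j\ge|w|$ do not depend on $w$. The oscillation of $u\circ f_{wv}$ tends to zero as $|w|\to\infty$. Hence the normalized restrictions of the measures $\om_w$ to $K_v$ converge, as $|w|\to\infty$, to one and the same measure.

2. Consider the non-negative subharmonic functions $g_w=g\circ f_w/\om(K_w)$ on $\C$. In $O$ the Riesz measure of $g_w$ is $\om_w$. So the functions $g_w+U^{\om_w}$ are positive and harmonic in $O$, and they are uniformly bounded on $K$. By Harnack's inequality, the $g_w$ are locally bounded and equicontinuous in $O$.

Let $i\in\{1,2\}$, and let $i^k$ be the word consisting of $k$ letters $i$. We have
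$$
g_{i^{k+j}}=g_{i^k}\circ f_i^{\,j}\big/\om_{i^k}(K_{i^j}),
$$
and the domains $f_i^{-j}(O)$ exhaust $\C$. A subsequence of $g_{i^k}$ therefore converges locally uniformly in $\C$ to a function $G_i\ge0$. Put
$$
K^{(i)}=\bigcup_{j\ge0}f_i^{-j}(K).
$$
This set meets $f_i^{-j}(O)$ exactly in $f_i^{-j}(K)$, so it is closed and totally disconnected. Also $f_i(K^{(i)})=K^{(i)}$. The function $G_i$ vanishes on $K^{(i)}$ and is harmonic on the complement, which is connected. Its Riesz measure charges $K_v$, so $G_i\not\equiv0$. Thus $K^{(i)}$ is exactly the zero set of $G_i$.

3. By Step 1 there is a constant $c>0$ for which $H=G_1-cG_2$ has no Riesz measure in $f_v(O)$. Then $H$ is harmonic there and vanishes on $K_v$. We claim that $H\equiv0$ in $f_v(O)$.

If not, its critical points are isolated, and $\nabla H(x)\ne0$ at some $x\in K_v$. All small cylinders containing $x$ then lie on one smooth arc. Since they are similar to $K$, the set $K$ lies on a line. Each $f_i$ preserves this line, so $g$, $G_1$, $G_2$ and $H$ are symmetric about it. The normal derivative of $H$ at $x$ is therefore zero. So is the tangential derivative, because $x$ is a limit of zeros of $H$ on the line. This contradiction proves the claim.

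4. The complement of $K^{(1)}\cup K^{(2)}$ is connected and dense. By unique continuation, $G_1=cG_2$ everywhere, and so $K^{(1)}=K^{(2)}$. This set is invariant under the group generated by $f_1$ and $f_2$. The two maps have different fixed points, so their commutator is a translation by some $t\ne0$. Conjugation by powers of $f_1$ gives the translations by $a_1^kt$, which tend to zero. A closed subgroup of $\C$ which is not discrete contains a line. Hence $K^{(1)}$ contains a line, which is impossible. \done

\head{Remark 7.1.} The proof does not give $c(K)$ in closed form. For non-linear repellers $\varphi$ can be lattice: it is constant for Julia sets of polynomials. In the lattice case we assert only the first statement of Theorem 3.

\section{A list of the asymptotic formulae}

We end with some consequences of Theorems 1--4. Several are most easily written in terms of the scale-invariant quantities
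$$
\cL_n(K)=\frac{\Delta_n(K)^{1/n}}{n\,(\ca K)^{n-1}} .
$$
For a set as in Theorem 2 which is regular for the Dirichlet problem, $\log\cL_n\to S(\om)-V$.

\head{Real sets.} Let $K\subset\R$ be any regular compact set, and let $c_j$ be the critical points of $g$, one in each bounded gap. Then
\begin{equation}\label{PW}
\lim_{n\to\infty}\cL_n(K)=2\exp\sum_jg(c_j).
\end{equation}
In particular, $E_n=n\log n+O(n)$ if and only if $K$ satisfies the Parreau--Widom condition $\sum g(c_j)<\infty$. For $K=[-1,-a]\cup[a,1]$ the limit is $2\sqrt{(1+a)/(1-a)}$.

To obtain (\ref{PW}) we need the identity $S(\om)-V=\log2+\sum g(c_j)$. It is familiar for Parreau--Widom sets, and we verify it in general. Let $K^k$ be the convex hull of $K$ with the first $k$ gaps removed, and mark the associated objects by the superscript $k$. The equilibrium density of $K^k$ is given by the classical formula (see \cite{Wi})
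$$
\rho^k(x)=\frac{\prod_{j\le k}|x-c_j^k|}{\pi\prod_e|x-e|^{1/2}},
$$
where $e$ runs over the $2k+2$ end points. From $\int\log|x-z|\,d\om(x)=g(z)-V$, and the same relation for $K^k$, we get
\begin{align*}
S(\om^k)-V^k&=\log2+\sum_{j\le k}g^k(c_j^k),\\
\int\log(2\pi\rho^k)\,d\om-V&=\log2+\sum_{j\le k}g(c^k_j).
\end{align*}
Since $g^k\uparrow g$, and the critical values are the maxima over the gaps, both right sides tend to $\log2+\sum g(c_j)$. The entropy is lower semicontinuous, so $S(\om)\le\liminf S(\om^k)$. On the other hand $\om\ge\om^k$ on $K$, so $S(\om)\ge\int\log(2\pi\rho^k)\,d\om$. The identity follows.

\head{External fields.} Let $Q:\R\to\R$ be continuous, with $Q(x)-\log|x|\to+\infty$ as $|x|\to\infty$. Let $\mu$ minimize $I(\mu)+2\int Q\,d\mu$ among probability measures, and let $I_Q$ be the minimum. Then
\begin{equation}\label{ext}
\min_{X\subset\R,\ |X|=n}\Big(2n\sum_{x\in X}Q(x)-\log\Delta(X)\Big)=n^2I_Q-n\log n-nS(\mu)+o(n).
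\end{equation}
If $S(\mu)=\infty$, this means that the coefficient of $n$ tends to $-\infty$.

Indeed, there is a constant $c$ such that $U^\mu+Q\le c$ on $\supp\mu$, $U^\mu+Q\ge c$ quasi-everywhere on $\R$, and $I_Q=2c-I(\mu)$. The expression being minimized equals
$$
n^2I_Q-F(X;n\mu)+2n\sum_{x\in X}\big(U^\mu(x)+Q(x)-c\big).
$$
So the minimum is at most $n^2I_Q-F_n(\mu)$. If $S(\mu)<\infty$, then $U^\mu$ is continuous and $U^\mu+Q\ge c$ on all of $\R$, and {\bf F3} shows that the minimum equals $n^2I_Q-F_n(\mu)$. Theorem 1 now gives (\ref{ext}). This is the expansion of \cite{SS}, with no hypothesis on $\mu$.

\head{The middle-third set.} By Theorem 4, the $n$-th diameters satisfy
\begin{equation}
\Delta_n^{1/(n(n-1))}=\ca K\,\Big(1+\frac{\log n}{Dn}+\frac{c(K)+\log\ca K}n+o\Big(\frac1n\Big)\Big).
\end{equation}
Here $D<\log2/\log3$ by \cite{MV}. The convergence is thus slower than the dimension of the set would suggest.

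\head{Continua.} Let $K$ be an analytic Jordan curve, and let $\phi$ map its exterior conformally onto the exterior of the unit disc, fixing infinity. Then $2\pi\rho=|\phi'|$, and the mean value property gives $S(\om)=V$. Hence $\cL_n\to1$.

Next let $K=P^{-1}([-1,1])$, where $P$ is a polynomial of degree $k$ with no critical values other than $\pm1$. Its leading coefficient has modulus $e^{kV}/2$, its critical points lie on $K$, and
$$
\rho=\frac{|P'|}{\pi k\sqrt{1-P^2}} .
$$
We have $\int\log|P'|\,d\om=\log(k/2)+V$ and $\int\log\sqrt{1-P^2}\,d\om=-\log2$. Hence $S(\om)=V+\log2$ and $\cL_n\to2$.

Both families are dense among the non-degenerate plane continua, in the Hausdorff metric. For the second family this is a theorem of C. J. Bishop \cite{Bi}, and for the first one takes level curves of the Green functions of these trees. The capacity and $\Delta_n$ are continuous on this space. So for each $k$, the sets $\bigcup_{n>k}\{\cL_n<1+1/k\}$ and $\bigcup_{n>k}\{\cL_n>2-1/k\}$ are open and dense. By Baire's theorem,
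\begin{equation}
\liminf_{n\to\infty}\cL_n(K)\le1,\qquad\limsup_{n\to\infty}\cL_n(K)\ge2
\end{equation}
for a residual set of continua. Some structural hypothesis, such as those of Theorems 2 and 4, is therefore needed for the linear term to exist.

\end{document}
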